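\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hq}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\Z}{\mathcal Z}
\newcommand{\M}{\mathcal M_0}
\newcommand{\ii}{\mathbf i}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Homogenisation of instantons of unbounded charge]{Homogenisation of instantons of unbounded charge under minimal integrability of the connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
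We determine all limits of sequences of $SU(2)$ instantons on a closed oriented Riemannian four-manifold when the charge is unrestricted and the connection forms are only bounded in $L^2$. The limit is a pair formed by a connection $A$ and a measure $\mu$, which appears as a capacitary term in the $\Gamma$-limit of the covariant Dirichlet energies. We prove that a pair occurs if and only if the self-dual curvature of $A$ has a density with respect to $\mu$ with values in an explicit convex body, a copy of the convex hull of $SO(3)$. Consequently, the weak $L^2$ limits of instantons are exactly the connections whose self-dual curvature is a finite measure. In particular the weak continuity of the anti-self-duality equation, known in $L^p$ for $p>2$, fails at $p=2$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we characterise the limits of sequences of solutions to the anti-self-duality equation
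\begin{equation}\label{asd}
F_A^+:=(dA+A\wedge A)^+=0\quad\text{on }X,
\end{equation}
where $X$ is a closed oriented Riemannian four-manifold and $A$ is an $SU(2)$-connection. We place no bound on the charge, that is, on the Yang--Mills energy. We only ask that in some gauge the connection forms be bounded in $L^2$, the largest Lebesgue space in which \eqref{asd} has a meaning. We prove that in the limit \eqref{asd} is replaced by the inequality
\begin{equation}\label{ineq}
\Lambda(F_A^+)\le\mu .
\end{equation}
Here $\Lambda$ is an explicit convex, positively one-homogeneous function. The measure $\mu$ is generated by the sequence: the covariant Laplacians converge to $\nabla_A^*\nabla_A+\mu$. We also prove that every pair $(A,\mu)$ satisfying \eqref{ineq} is such a limit.

\medskip

For bounded charge the limits are described by the compactness theory of Uhlenbeck \cite{U}, see \cite[Section 4.4]{DK}: energy concentrates at finitely many points and the limit is again an instanton. Much less is known when the charge diverges. Taubes \cite{T82,T84} constructed instantons by grafting concentrated ones onto a background connection. Donaldson \cite{D} used a large number of such grafts to prove a Runge theorem, in which a local solution of \eqref{asd} on $S^4$ is approximated by global ones. On the side of rigidity, Chen and Giron \cite{CG} used the div-curl structure of the curvature to prove weak continuity results for connections bounded in $L^p$. They observe in \cite[Remark 3.1]{CG} that \eqref{asd} is stable under weak $L^p$ convergence for $p>2$. A different failure of weak closedness, which concerns stationary Yang--Mills connections, is studied in \cite{HLW}. These results leave open whether \eqref{asd} is stable at the endpoint $p=2$ and, if not, what its closure is.

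To see what happens at the endpoint, consider the basic instanton \cite{BPST} of scale $\lambda$ on $\R^4$. The least covariant Dirichlet energy of a section with a given unit limit at infinity is $2\pi^2\lambda^2$ (the minimiser already appears in \cite{tH}). Hence the instanton acts on sections as a hole of capacity $2\pi^2\lambda^2$. A cloud of instantons with spacing $\ell$ has capacity density of order one when $\lambda\sim\ell^2$. This is the critical scaling, in dimension four, of the theory of perforated domains of Marchenko and Khruslov \cite{MK} and Cioranescu and Murat \cite{CM}, where the holes produce a zero-order term in the limit. Unlike a hole, an instanton also has an orientation in $SO(3)$, and it acts on the surrounding field as a dipole \cite{CDG}. Its dipole moment is its capacity times its orientation. Averaging over the cloud suggests that $F_A^+/\mu$ lies in a copy of $\conv SO(3)$, and this is the meaning of \eqref{ineq}.

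The main result, Theorem \ref{main}, shows that this picture of a dilute cloud gives the exact constraint for \emph{every} sequence bounded in $L^2$, however its curvature is distributed. It also shows that there is no other constraint, even for $A\in L^2$ and singular $\mu$, and with no assumption on the metric or on $b^+(X)$. The statement is analogous to the description of high-frequency limits of vacuum spacetimes conjectured by Burnett \cite{B}, with \eqref{ineq} in the role of an energy condition.

The idea that many small instantons can absorb the self-dual curvature of a given connection is due to Taubes and Donaldson. The mere approximability of smooth connections should be regarded as a consequence of their method. To our knowledge, the identification of the capacitary term, the sharp inequality \eqref{ineq} and the resulting description of the closure are new. We do not treat other structure groups, nor sequences which are unbounded in $L^2$ in every gauge.

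The proof of \eqref{ineq} rests on correctors in the sense of \cite{CM,DMG}. Since the fibre is a quaternionic line, a single corrector determines the whole $\Gamma$-limit. Its defect of strong convergence yields both $\mu$ and $F_A^+$, and these are compared by a pointwise algebraic identity. For the converse we glue a cloud of instantons which cancels $F_A^+$ only in the weak sense, and then correct it to an exact solution. The correction is estimated in a norm defined by the Green function, as in the work of Taubes and Donaldson \cite{T92,D}. No obstruction arises, because varying the scales in the cloud makes the linearised operator uniformly surjective.

\medskip

The paper is organised as follows. Section \ref{s:setup} fixes the setting and Section \ref{s:main} contains the statements. The variational tools are collected in Section \ref{s:var} and the gauge-theoretic ones in Section \ref{s:gauge}. In Section \ref{s:cloud} we realise regular pairs $(A,\mu)$ by clouds of instantons. The proofs are completed in Section \ref{s:proof}.

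\section{Notation and setup}\label{s:setup}

\subsection{Notation}
The manifold $X$ is smooth, closed, connected and oriented, and $\Delta=d^*d\geq0$. We write $\|\cdot\|_p$ for $L^p$ norms and identify a density with the corresponding measure. The quaternions $\Hq$ have oriented orthonormal basis $\ii_0=1,\ii_1,\ii_2,\ii_3$ and scalar product $\langle p,q\rangle=\operatorname{Re}(\bar pq)$. We identify $SU(2)$ with the unit quaternions and its Lie algebra with $\Imm\Hq$. Wedge products include quaternion multiplication, and the superscript $+$ denotes the self-dual part of a $2$-form.

Functions in $H^1$ are identified with their quasi-continuous representatives. We set $\Z:=H^1(X;\Hq)\cap L^\infty$. Every $z\in\Z$ is the limit, in $H^1$ and quasi-everywhere, of uniformly bounded smooth functions. A sequence $(z_j)\subset\Z$ is called \emph{null} if it is uniformly bounded and $z_j\wto0$ in $H^1$. In that case $|z_j||b|\to0$ in $L^2$ for every fixed $b\in L^2$.

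We denote by $\M$ the class of finite nonnegative Borel measures which vanish on sets of zero $H^1$-capacity. By \cite{BGO} and a partition of unity, a finite signed measure $\mu$ vanishes on such sets if and only if $\mu=f+T$ with $f\in L^1$ and $T\in H^{-1}$. Then $\int z\,d\mu=\int fz+T(z)$ for real $z\in\Z$.

\subsection{Connections and energies}
Let $\A$ be the space of $\Imm\Hq$-valued $1$-forms of class $L^2$. For $A\in\A$ the distribution $F_A^+$ belongs to $L^1+H^{-1}$, and $A$ is a \emph{weak solution} if $F_A^+=0$.

We say that $A\in\A$ \emph{represents a smooth connection} if it is the form of a smooth connection on some $SU(2)$-bundle, in a smooth trivialisation defined off a finite set. Every smooth connection on every $SU(2)$-bundle over $X$ can be represented in this way, with a singularity of order $|x|^{-1}$ at one point. If the connection is anti-self-dual we call $A$ an \emph{instanton}. Since points have zero capacity, instantons are weak solutions.

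For $\phi\in L^2(X;\Hq)$ let $\nabla_A\phi:=d\phi+A\phi$. Given $\mu\in\M$ we define
\[
\E_{A,\mu}(\phi):=\int_X|\nabla_A\phi|^2+\int_X|\phi|^2\,d\mu\qquad\text{if }\nabla_A\phi\in L^2,
\]
and $\E_{A,\mu}(\phi):=+\infty$ otherwise. This is meaningful because $|\phi|\in H^1$ in the first case (Lemma \ref{basic}). We write $\E_A:=\E_{A,0}$. If $A$ represents a smooth connection, $\E_A$ is the quadratic form of its covariant Laplacian on the fundamental bundle, again because points have zero capacity.

\subsection{The constraint}
On $\R^4=\Hq$ let $dx=\sum_\nu\ii_\nu\,dx_\nu$ and
\[
\Omega:=dx\wedge d\bar x=-2\sum_{a=1}^3\ii_a\,\omega_a ,
\]
where $\omega_1=dx_0\wedge dx_1+dx_2\wedge dx_3$ and $\omega_2,\omega_3$ are obtained by cyclic permutation of $1,2,3$. The form $\Omega$ is self-dual. A \emph{frame} at $y\in X$ is an orientation-preserving isometry $e\colon T_yX\to\Hq$, viewed as a $1$-form. We set
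\[
\K_y:=\conv\{\tfrac14\,e\wedge\bar e\colon e\text{ a frame at }y\},\qquad \Lambda(F):=\inf\{t>0\colon F\in t\K_y\}.
\]
In any frame $\K_y=\conv\{\frac14p\,\Omega\,\bar p\colon|p|=1\}$. Writing $F=\sum F_{ab}\,\ii_a\omega_b$, this is $-\frac12\conv SO(3)$. Since $SO(3)$ spans the $3\times3$ matrices and has mean zero, $0$ is an interior point of $\K_y$. Thus $\Lambda$ is finite, continuous and sublinear.

For a finite measure $F$ with values in the self-dual forms we set $\Lambda(F):=\Lambda(dF/d|F|)\,|F|$. Then $\Lambda(F)\le\mu$ means that $F=G\mu$ with $G(y)\in\K_y$ for $\mu$-a.e.\ $y$.

\begin{remark}
If $s_1\geq s_2\geq s_3$ are the singular values of $(F_{ab})$, the known description of $\conv SO(3)$ (see \cite{SPW}) gives $\Lambda(F)=2\big(s_1+s_2+\operatorname{sgn}(\det F)\,s_3\big)$. This formula is not used below.
\end{remark}

\section{Statement of the main result}\label{s:main}

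We say that $(A_j)\subset\A$ \emph{converges to the pair} $(A,\mu)\in\A\times\M$ if $A_j\wto A$ in $L^2$ and $\E_{A_j}$ $\Gamma$-converges to $\E_{A,\mu}$ in the strong topology of $L^2(X;\Hq)$. The pair is uniquely determined by the sequence.

\begin{theorem}\label{main}
Let $X$ be a closed connected oriented Riemannian four-manifold.
\begin{itemize}
\item[(i)] Every bounded sequence in $\A$ has a subsequence $(A_j)$ which converges to a pair $(A,\mu)\in\A\times\M$, and $\mu(X)\le\liminf_j\|A_j-A\|_2^2$.
\item[(ii)] If a sequence of weak solutions converges to $(A,\mu)$, then $F_A^+$ is a finite measure and $\Lambda(F_A^+)\le\mu$.
\item[(iii)] Let $(A,\mu)\in\A\times\M$ be such that $F_A^+$ is a finite measure and $\Lambda(F_A^+)\le\mu$. Then there are instantons $A_j$ converging to $(A,\mu)$. They can be chosen so that $A_j\to A$ in $L^p$ for all $p<2$ and $\limsup_j\|A_j-A\|_2^2\le\frac32\mu(X)$.
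\end{itemize}
\end{theorem}

The theorem settles the closure problem in every Lebesgue space. Part (c) below is essentially the observation of \cite{CG}, which we include with the additional information that $\mu=0$.

\begin{corollary}\label{cor}
\begin{itemize}
\item[(a)] For $1\le p<2$, instantons are dense in the $\Imm\Hq$-valued $1$-forms of class $L^p$.
\item[(b)] A form $A\in\A$ is the weak $L^2$ limit of a sequence of instantons if and only if $F_A^+$ is a finite measure.
\item[(c)] If weak solutions $A_j$ converge weakly to $A$ in $L^p$ for some $2<p<\infty$, then they converge to $(A,0)$, and $A$ is a weak solution.
\end{itemize}
\end{corollary}

\begin{remark}[Convergence of the spectra]
The energies are equi-coercive by Lemma \ref{basic}. Hence convergence to $(A,\mu)$ implies norm resolvent convergence of $\nabla_{A_j}^*\nabla_{A_j}$ to $\nabla_A^*\nabla_A+\mu$, and so convergence of each eigenvalue, which is a gauge-invariant statement. For instance, taking $A=0$, every operator $\Delta+V$ on $L^2(X;\Hq)$ with $0\le V\in L^1$ is a limit of instanton Laplacians.
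\end{remark}

\section{Variational building blocks}\label{s:var}

We begin with three elementary properties of the energies. Let $T_M\phi:=\phi\min\{1,M/|\phi|\}$.

\begin{lemma}\label{basic}
Let $A\in\A$, $\mu\in\M$, and let $\phi\in L^2$ satisfy $\nabla_A\phi\in L^2$.
\begin{itemize}
\item[(a)] We have $|d|\phi||\le|\nabla_A\phi|$ and
$\|\phi\|_4+\|d\phi\|_{4/3}\le C(1+\|A\|_2)(\|\phi\|_2+\|\nabla_A\phi\|_2)$.
\item[(b)] We have $T_M\phi\in\Z$ and $\E_{A,\mu}(T_M\phi)\le\E_{A,\mu}(\phi)$, and the left-hand side tends to the right-hand side as $M\to\infty$.
\item[(c)] If $A_j\wto A$ and $\phi_j\to\psi$ in $L^2$, with $\nabla_{A_j}\phi_j$ bounded in $L^2$, then $\nabla_{A_j}\phi_j\wto\nabla_A\psi$ in $L^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $A\phi\in L^1$, we have $\phi\in W^{1,1}$. As $\langle\phi,A\phi\rangle=0$, the chain rule gives $d|\phi|=\langle\phi/|\phi|,\nabla_A\phi\rangle$ on $\{\phi\ne0\}$. Then (a) follows from the embedding $H^1\subset L^4$ and H\"older's inequality. On $\{|\phi|>M\}$ the form $\nabla_AT_M\phi$ is $M/|\phi|$ times the component of $\nabla_A\phi$ orthogonal to $\phi$. Moreover $A\,T_M\phi\in L^2$, and (b) follows. Finally, (c) holds because $A_j\phi_j\to A\psi$ in distributions.
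\end{proof}

By (a), if $(A_j)$ is bounded in $\A$, then sequences with bounded $L^2$ norm and bounded energy are precompact in $L^2$. By (b) and (c), we have the following reduction. To prove that $\E_{A_j,\mu_j}$ $\Gamma$-converges to $\E_{A,\mu}$ when $A_j\wto A$, it suffices to find recovery sequences for $\phi\in\Z$, and to prove the liminf inequality, along every subsequence, when $\phi\in\Z$ and $(\phi_j-\phi)$ is null.

The next result identifies the $\Gamma$-limit from one sequence of correctors, following the scheme of \cite{CM,DMG}.

\begin{proposition}\label{corr}
Let $A_j\wto A$ in $L^2$, let $(w_j-1)$ be null, and set $\beta_j:=\nabla_{A_j}w_j-A$. Assume that $|\beta_j|^2$ converges weakly$^*$ to a measure $\mu$, and that
\begin{equation}\label{orth}
\int_X\langle\beta_j,\nabla_{A_j}z_j\rangle\to0\qquad\text{for every null sequence }(z_j).
\end{equation}
Then $\mu\in\M$ and $(A_j)$ converges to $(A,\mu)$.
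\end{proposition}

\begin{proof}
By Lemma \ref{basic}(c), $\beta_j\wto0$ and $\nabla_{A_j}z_j\wto0$ for null $(z_j)$. The hypotheses pass to subsequences. For $z\in\Z$ we have
\begin{equation}\label{prod}
\nabla_{A_j}(w_jz)=\nabla_Az+\beta_jz+(w_j-1)\,dz .
\end{equation}

\emph{Step 1: The measure $\mu$.} Let $z_j$ be real, with $|z_j|\le1$ and $z_j\to0$ strongly in $H^1$. Then $(w_jz_j)$ is null, and \eqref{orth} and \eqref{prod} give $\int|\beta_j|^2z_j\to0$. Since this holds along every subsequence, for each $\varepsilon>0$ there is $\delta>0$ such that
\[
\limsup_j\Big|\int|\beta_j|^2z\Big|\le\varepsilon\qquad\text{whenever }z\text{ is real},\ |z|\le1,\ \|z\|_{H^1}\le\delta.
\]
Taking smooth $0\le z\le1$ equal to $1$ on a compact set of zero capacity, we find that $\mu\in\M$. Approximating by uniformly bounded smooth functions, we then get $\int|\beta_j|^2z\to\int z\,d\mu$ for every real $z\in\Z$.

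\emph{Step 2: Recovery sequences.} Let $\phi\in\Z$. For $z=\phi$ the last term in \eqref{prod} tends to $0$ in $L^2$. As $\beta_j\phi\wto0$, Step 1 with $z=|\phi|^2$ gives $\E_{A_j}(w_j\phi)\to\E_{A,\mu}(\phi)$.

\emph{Step 3: The liminf inequality.} Let $(\phi_j-\phi)$ be null. Then $z_j:=\phi_j-w_j\phi$ and $z_j\bar\phi$ are null, and
\[
\langle\beta_j\phi,\nabla_{A_j}z_j\rangle=\langle\beta_j,\nabla_{A_j}(z_j\bar\phi)-z_j\,d\bar\phi\rangle .
\]
By \eqref{orth} and \eqref{prod}, $\int\langle\nabla_{A_j}(w_j\phi),\nabla_{A_j}z_j\rangle\to0$. Therefore $\E_{A_j}(\phi_j)\geq\E_{A_j}(w_j\phi)+o(1)$, and we conclude by Step 2.
\end{proof}

We next show that regular pairs satisfying the strict constraint are dense.

\begin{lemma}\label{smooth}
Let $(A,\mu)$ be as in Theorem \ref{main}(iii). There are smooth forms $A_n\to A$ in $L^2$ and continuous functions $m_n>\Lambda(F_{A_n}^+)$ such that $\int m_n\to\mu(X)$ and $\E_{A_n,m_n}$ $\Gamma$-converges to $\E_{A,\mu}$.
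\end{lemma}

\begin{proof}
Cover $X$ by finitely many charts with smooth frames, and fix a subordinate partition of unity. Let $J_n$ be the mollifier which localises by the partition, convolves the components in each frame with a standard nonnegative kernel of radius tending to $0$, and adds the results. Set $A_n:=J_nA$. By Friedrichs' lemma, $d^+J_nA-J_nd^+A\to0$ in $L^2$. Both $(A_n\wedge A_n)^+$ and $J_n(A\wedge A)^+$ tend to $(A\wedge A)^+$ in $L^1$. Hence the smooth forms $R_n:=F_{A_n}^+-J_nF_A^+$ tend to $0$ in $L^1$.

The set $\K_y$ is convex and does not depend on $y$ in a frame, so $\Lambda(J_nF_A^+)\le J_n\mu$. Therefore
\[
m_n:=J_n\mu+\Lambda(R_n)+1/n>\Lambda(F_{A_n}^+).
\]
Write $\mu=f+T$ with $f\in L^1$ and $T\in H^{-1}$. Then $m_n=f_n+J_nT$, with $f_n\to f$ in $L^1$ and $J_nT\to T$ in $H^{-1}$. If $\phi\in\Z$ and $(\phi_n-\phi)$ is null, then $(|\phi_n|^2-|\phi|^2)$ is null, and so $\int|\phi_n|^2m_n\to\int|\phi|^2d\mu$. Together with Lemma \ref{basic}(c) this gives the liminf inequality. Constant sequences are recovery sequences for $\phi\in\Z$, since $A_n\to A$ strongly.
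\end{proof}

\section{Gauge-theoretic building blocks}\label{s:gauge}

The following identity is the source of the set $\K$.

\begin{lemma}\label{alg}
For every real-linear map $b\colon T_yX\to\Hq$ we have $(\bar b\wedge b)^+\in|b|^2\K_y$.
\end{lemma}

\begin{proof}
Identify $T_yX$ with $\Hq$ by a frame. From $\sum_\nu\ii_\nu\,p\,\bar\ii_\nu=4\operatorname{Re}p$ we see that the sixteen forms $\ii_\alpha\,d\bar x\,\ii_\beta$ are orthogonal, with squared norm $4$. Hence $b=\sum_\alpha\ii_\alpha\,d\bar x\,q_\alpha$ with $q_\alpha\in\Hq$ and $|b|^2=4\sum_\alpha|q_\alpha|^2$. A direct computation gives $dx\,\ii_1\wedge d\bar x=2(dx_0\wedge dx_1-dx_2\wedge dx_3)$, which is anti-self-dual, and likewise for $\ii_2,\ii_3$. Since $\bar\ii_\alpha\ii_\beta$ is imaginary for $\alpha\ne\beta$,
\[
(\bar b\wedge b)^+=\sum_{\alpha,\beta}\bar q_\alpha\,(dx\,\bar\ii_\alpha\ii_\beta\wedge d\bar x)^+q_\beta=\sum_\alpha\bar q_\alpha\,\Omega\,q_\alpha\in|b|^2\K_y .\qedhere
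\]
\end{proof}

\subsection{The basic instanton}
On $\R^4\setminus\{0\}$ let $r=|x|$, $\hat x=x/r$, and
\[
\sigma:=\hat x\,d\bar{\hat x}=\frac{\Imm(x\,d\bar x)}{r^2},\qquad f_\lambda:=\frac{\lambda^2}{r^2+\lambda^2},\qquad k_\lambda:=f_\lambda(1-f_\lambda),\qquad w_\lambda:=\sqrt{1-f_\lambda}.
\]
The form $f_\lambda\sigma$ is the instanton of \cite{BPST}. The gauge transformation $\hat x$ turns it into the smooth form $\Imm(\bar x\,dx)/(r^2+\lambda^2)$. It turns the infinitesimal variation $k_\lambda\sigma$ into the smooth form $-\lambda^2\Imm(\bar x\,dx)/(r^2+\lambda^2)^2$.

Let $\nabla^\lambda:=d+f_\lambda\sigma$. The form $\sigma$ is divergence-free and tangential, with $|\sigma|^2=3/r^2$. Moreover $r^{-3}(r^3w_\lambda')'=3r^{-2}f_\lambda^2w_\lambda$. Hence
\begin{equation}\label{harm}
(\nabla^\lambda)^*\nabla^\lambda w_\lambda=0,\qquad \nabla^\lambda w_\lambda=\frac{\lambda^2(dr+r\sigma)}{(r^2+\lambda^2)^{3/2}},
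\end{equation}
and integration gives
\begin{equation}\label{ints}
\int_{\R^4}|\nabla^\lambda w_\lambda|^2=2\pi^2\lambda^2,\qquad\int_{\R^4}|f_\lambda\sigma|^2=3\pi^2\lambda^2 .
\end{equation}
Fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$, and set $\chi_\ell:=\chi(r/\ell)$.

\begin{lemma}\label{model}
Let $0<\lambda\le\min\{\ell/2,C_0\ell^2\}$, and set
\[
a:=\chi_\ell f_\lambda\sigma,\qquad c:=\chi_\ell k_\lambda\sigma,\qquad\gamma:=-\lambda^2r^{-3}\partial_r\chi_\ell .
\]
Then $0\le\gamma\le C$ and $\int\gamma=2\pi^2\lambda^2$. For the Euclidean metric and $r>0$,
\begin{gather}
r|a|+r|c|+r^2|F_a|+r^2|d_ac|\le Cf_\lambda,\label{size}\\
|F_a^++\tfrac14\gamma\,\Omega|+|d_a^+c+\tfrac14\gamma\,\Omega|\le Cf_\lambda .\label{dip}
\end{gather}
Here $d_ac=dc+a\wedge c+c\wedge a$, and $C$ depends only on $C_0$ and $\chi$.
\end{lemma}

\begin{proof}
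The claims on $\gamma$ are immediate. Since $d\sigma=-\sigma\wedge\sigma$, for radial $f,k$ we have
\[
F_{f\sigma}=f'\,dr\wedge\sigma-f(1-f)\,\sigma\wedge\sigma,\qquad d_{f\sigma}(k\sigma)=k'\,dr\wedge\sigma-(1-2f)k\,\sigma\wedge\sigma,
\]
and \eqref{size} follows. The form $\Omega=d(r^2\sigma)=2r\,dr\wedge\sigma-r^2\sigma\wedge\sigma$ is self-dual, and the Hodge star exchanges radial and tangential $2$-forms. So each of its two terms has self-dual part $\Omega/2$. Using $f_\lambda'=-2k_\lambda/r$ and $k_\lambda'=-2(1-2f_\lambda)k_\lambda/r$ we obtain
\[
F_a^+=\Big(\frac{f_\lambda\,\partial_r\chi_\ell}{4r}+\frac{\chi_\ell(1-\chi_\ell)f_\lambda^2}{2r^2}\Big)\Omega,\qquad
d_a^+c=\Big(\frac{k_\lambda\,\partial_r\chi_\ell}{4r}+\frac{\chi_\ell(1-\chi_\ell)f_\lambda k_\lambda}{r^2}\Big)\Omega .
\]
Both vanish outside $\{\ell/2\le r\le\ell\}$. On this annulus $f_\lambda$ and $k_\lambda$ equal $\lambda^2/r^2+O(f_\lambda^2)$, and $f_\lambda/r^2\le C$. This proves \eqref{dip}.
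\end{proof}

\subsection{From approximate to exact solutions}
In the next statement the error is not small in any Lebesgue norm. Weak convergence always refers to the given trivialisations.

\begin{proposition}\label{exact}
Let $(B_j)$ be a bounded sequence in $\A$ whose elements represent smooth connections, and let $D_j:=d_{B_j}^+$. Assume the following.
\begin{itemize}
\item[(H1)] The forms $F_{B_j}^+$ are bounded in $L^\infty$ and converge weakly to $0$ in $L^2$.
\item[(H2)] For every continuous $\Imm\Hq$-valued self-dual form $v$ there are smooth $1$-forms $c_j$, with values in the adjoint bundles and bounded in $L^2$, such that $D_jc_j\wto v$ in $L^2$.
\end{itemize}
Then for large $j$ there are instantons $A_j$ with $\|A_j-B_j\|_2\to0$.
\end{proposition}

\begin{proof}
Let $L_j:=D_jD_j^*$ act on smooth self-dual forms $u$ with values in the adjoint bundle, and let $\nabla$ be the covariant derivative induced by $B_j$. The Weitzenb\"ock formula \cite[Chapter 6]{FU} reads
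\begin{equation}\label{weitz}
2L_ju=\nabla^*\nabla u+\mathcal R_ju ,
\end{equation}
where $\mathcal R_j$ depends linearly on the curvature of $X$ and on $F_{B_j}^+$. By (H1), $|\mathcal R_j|\le C$. All constants below are independent of $j$.

\emph{Step 1: Coercivity.} As in Lemma \ref{basic}(a), a sequence $(u_j)$ with $\|u_j\|_2+\|\nabla u_j\|_2\le C$ is bounded in $L^4\cap W^{1,4/3}$ in the given trivialisations. Hence it is precompact in $L^2$. We claim that for large $j$
\begin{equation}\label{coer}
\|u\|_2\le C\|D_j^*u\|_2 .
\end{equation}
Otherwise, along a subsequence, $\|u_j\|_2=1$ and $\|D_j^*u_j\|_2\to0$. By \eqref{weitz} we may assume that $u_j\to u$ in $L^2$, so that $\|u\|_2=1$. By (H2), $\int\langle u,v\rangle=\lim\int\langle D_j^*u_j,c_j\rangle=0$ for every continuous $v$, a contradiction. In particular the self-adjoint elliptic operator $L_j$ is invertible.

\emph{Step 2: Linear estimates.} Let $\mathcal G:=(\Delta+1)^{-1}$. Its kernel is positive and at most $C\operatorname{dist}^{-2}$, and $\mathcal G1=1$. Set
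\[
\|g\|_*:=\big\|\mathcal G|g|\big\|_\infty,\qquad N(u):=\|u\|_\infty+\big\||\nabla u|^2\big\|_*^{1/2}.
\]
Then $\|g\|_1\le C\|g\|_*\le C\|g\|_3$. Let $L_ju=g$. By \eqref{weitz} and Kato's inequality,
\begin{equation}\label{kato}
(\Delta+1)|u|\le2|g|+C|u|,\qquad\tfrac12(\Delta+1)|u|^2+|\nabla u|^2\le2|u||g|+C|u|^2 .
\end{equation}
By \eqref{coer}, $\|u\|_2^2\le C\|u\|_\infty\|g\|_*$. Applying $\mathcal G$ to the first inequality in \eqref{kato} gives
\[
\|u\|_\infty\le2\|g\|_*+C\|u\|_3\le2\|g\|_*+C\|u\|_\infty^{2/3}\|g\|_*^{1/3},
\]
and so $\|u\|_\infty\le C\|g\|_*$. Applying $\mathcal G$ to the second one gives
\begin{equation}\label{lin}
\big\||\nabla u|^2\big\|_*\le C\|u\|_\infty\|g\|_*,\qquad\text{hence}\qquad N(L_j^{-1}g)\le C\|g\|_* .
\end{equation}

\emph{Step 3: The first approximation.} Let $u_j^0:=-L_j^{-1}F_{B_j}^+$. By (H1) and \eqref{lin}, $N(u_j^0)\le C$, so $(u_j^0)$ is precompact in $L^2$. By \eqref{coer} and (H1),
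\[
\|u_j^0\|_2^2\le C\Big|\int\langle u_j^0,F_{B_j}^+\rangle\Big|\to0 ,
\]
and thus $\|u_j^0\|_3\to0$. For every $\kappa\geq1$, \eqref{kato} gives $(\Delta+\kappa)|u_j^0|\le C+\kappa|u_j^0|$. Therefore $\|u_j^0\|_\infty\le C/\kappa+C_\kappa\|u_j^0\|_3$. It follows that $\|u_j^0\|_\infty\to0$, and then $N(u_j^0)\to0$ by the first inequality in \eqref{lin}.

\emph{Step 4: The nonlinear equation.} The connection $B_j+D_j^*u$ is anti-self-dual if and only if
\begin{equation}\label{nonlin}
L_ju+Q(u)=-F_{B_j}^+,\qquad Q(u):=(D_j^*u\wedge D_j^*u)^+ .
\end{equation}
Since $|D_j^*u|\le C|\nabla u|$, the Cauchy--Schwarz inequality gives
\[
\|Q(u)-Q(u')\|_*\le C\big(N(u)+N(u')\big)N(u-u').
\]
By \eqref{lin} and Step 3, for large $j$ the map $u\mapsto u_j^0-L_j^{-1}Q(u)$ is a contraction, for the norm $N$, of the set of smooth forms with $N(u)\le2N(u_j^0)$. Its iterates converge uniformly and in $H^1$ to a continuous weak solution $u_j$ of \eqref{nonlin}, with $\|\nabla u_j\|_2\le CN(u_j^0)$.

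By \eqref{weitz}, \eqref{nonlin} is a system with smooth coefficients, scalar principal part and quadratic growth in the gradient. Continuous $H^1$ solutions of such systems are smooth (see \cite[Chapter 8]{LU}). Hence $A_j:=B_j+D_j^*u_j$ is an instanton, and $\|A_j-B_j\|_2\le CN(u_j^0)\to0$.
\end{proof}

\section{Discrete approximation of the limit pair}\label{s:cloud}

We now prove Theorem \ref{main}(iii) for regular pairs.

\begin{proposition}\label{cloud}
Let $A\in\A$ be smooth and let $m$ be a continuous function with $m>\Lambda(F_A^+)$. Then there are instantons $A_j$ converging to $(A,m)$ such that $A_j\to A$ in $L^1$ and $\limsup_j\|A_j-A\|_2^2\le\frac32\int m$.
\end{proposition}

\begin{proof}
Constants may depend on $X$, $A$ and $m$, but not on $j$.

\emph{Step 1: Centres, orientations and scales.} Choose $\eta\in(0,1)$ such that $F_A^+/m\in(1-\eta)^2\K_y$ at every point $y$. Choose unit quaternions $p_1,\dots,p_n$ such that the convex hull of the forms $\frac14p_\alpha\Omega\bar p_\alpha$ contains $(1-\eta)\K$, where $\K$ is the model set on $\R^4$. These forms span the whole space, and $0$ is a convex combination of them with positive weights. Hence every point of $(1-\eta)^2\K$ is a convex combination of them with weights bounded below by some $\tau>0$.

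Let $\delta=\delta_j\to0$. Take a maximal $2\delta$-separated set $\{y_i\}\subset X$. Its Voronoi cells $V_i$ contain the balls of radius $\delta$ about the $y_i$ and have diameter at most $4\delta$. Fix a frame $e_i$ at $y_i$ and put $K_{i\alpha}:=\frac14p_\alpha(e_i\wedge\bar e_i)\bar p_\alpha$. By the above there are $\lambda_{i\alpha}>0$ such that
\begin{equation}\label{scales}
\sum_\alpha2\pi^2\lambda_{i\alpha}^2=|V_i|\,m(y_i),\qquad\sum_\alpha2\pi^2\lambda_{i\alpha}^2K_{i\alpha}=|V_i|\,F_A^+(y_i),\qquad\lambda_{i\alpha}^2\geq|V_i|/C .
\end{equation}
In $V_i$ choose $n$ disjoint open balls $U_{i\alpha}$ of radius $\ell:=\delta/(2n)$. On $U_{i\alpha}$ we use the normal coordinates $x\in\Hq$ given by the parallel transport of the frame $p_\alpha e_i$ to the centre. There are at most $C\ell^{-4}$ balls, and $\lambda_{i\alpha}\le C\ell^2$, so Lemma \ref{model} applies for large $j$. When working on one ball we drop the indices. We will use that
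\begin{equation}\label{small}
\sum_{i,\alpha}\int_{U_{i\alpha}}f_\lambda\le C\ell^2,\qquad\sum_{i,\alpha}\int_{U_{i\alpha}}\frac{f_\lambda}r\le C\ell .
\end{equation}

\emph{Step 2: The approximate solutions.} On a ball let $h:=\exp(-\sum_\nu A_\nu(0)x_\nu)$ and $A^h:=h^{-1}Ah+h^{-1}dh$. Then $|h-1|+|A^h|\le Cr$, and the first derivatives of $h$ and $A^h$ are bounded. Define $B_j:=A$ outside the balls, and on each ball define $B_j$ by
\[
B_j^h:=\tilde A+a,\qquad\tilde A:=(1-\chi_\lambda)A^h ,
\]
with $a$ as in Lemma \ref{model}. Near the centre $B_j^h=f_\lambda\sigma$, so $B_j$ represents a smooth connection. On each ball $B_j-A=h\,a\,h^{-1}+O(\lambda)$. By \eqref{ints}, \eqref{scales} and \eqref{small},
\begin{equation}\label{close}
\|B_j-A\|_1\to0,\qquad\limsup_j\|B_j-A\|_2^2\le\tfrac32\int m .
\end{equation}

\emph{Step 3: Verification of (H1).} On each ball, away from the centre,
\[
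h^{-1}F_{B_j}h=F_{\tilde A}+F_a+\tilde A\wedge a+a\wedge\tilde A .
\]
The form $F_{\tilde A}-F_{A^h}$ is bounded and supported in $\{r\le\lambda\}$, where $f_\lambda\geq\frac12$. Since $|\tilde A|\le Cr$, the last two terms are $O(f_\lambda)$ by \eqref{size}. The Riemannian and Euclidean self-dual projections differ by $O(r^2)$, which contributes another $O(f_\lambda)$ when applied to $F_a$. By \eqref{dip} and $h=1+O(\ell)$ we get
\begin{equation}\label{err}
F_{B_j}^+=F_A^+-\tfrac14\gamma\,\Omega+O(f_\lambda+\ell)\qquad\text{on each ball.}
\end{equation}
Thus $F_{B_j}^+$ is uniformly bounded, and by \eqref{small} the remainder tends to $0$ in $L^1$. For a continuous self-dual test form $\xi$,
\[
\int_{U_{i\alpha}}\langle\tfrac14\gamma\,\Omega,\xi\rangle=2\pi^2\lambda_{i\alpha}^2\big(\langle K_{i\alpha},\xi(y_i)\rangle+o(1)\big),
\]
uniformly in $i$ and $\alpha$. By \eqref{scales} the sum of these integrals tends to $\int\langle F_A^+,\xi\rangle$. This proves (H1).

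\emph{Step 4: Verification of (H2).} Let $v$ be continuous. The $K_{i\alpha}$ span the fibre and $\lambda_{i\alpha}^2\geq|V_i|/C$. So there are real numbers $s_{i\alpha}$ with $|s_{i\alpha}|\le C\|v\|_\infty$ and
\[
\sum_\alpha s_{i\alpha}\,2\pi^2\lambda_{i\alpha}^2K_{i\alpha}=-|V_i|\,v(y_i).
\]
Let $c_j:=s_{i\alpha}\,h\,c\,h^{-1}$ on $U_{i\alpha}$, with $c$ as in Lemma \ref{model}, and $c_j:=0$ elsewhere. This is a smooth form with values in the adjoint bundle, and it is bounded in $L^2$ because $|c|\le|a|$. We have $d_{B_j^h}c=d_ac+\tilde A\wedge c+c\wedge\tilde A$. Exactly as for \eqref{err},
\[
D_jc_j=s_{i\alpha}\big(-\tfrac14\gamma\,\Omega+O(f_\lambda+\ell)\big)\qquad\text{on }U_{i\alpha}.
\]
Hence $D_jc_j\wto v$ in $L^2$. Proposition \ref{exact} now gives instantons $A_j$ with $\|A_j-B_j\|_2\to0$. They inherit \eqref{close}, and in particular $A_j\wto A$ in $L^2$.

\emph{Step 5: Identification of the capacitary term.} We apply Proposition \ref{corr}. As $\|A_j-B_j\|_2\to0$ and null sequences are uniformly bounded, we may check its hypotheses with $B_j$ in place of $A_j$. Let $w_j:=1-\chi_\ell(1-w_\lambda)$ on each ball and $w_j:=1$ elsewhere. This function is real, and $0\le1-w_j\le f_\lambda$ on each ball. On $\{\ell/2\le r\le\ell\}$ we have $f_\lambda/r\le C\ell$. Therefore, on each ball,
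\[
\nabla_{B_j}w_j-A=\beta_j'+O(f_\lambda+\ell),\qquad\beta_j':=h\,(\chi_\ell\nabla^\lambda w_\lambda)\,h^{-1} ,
\]
and we set $\beta_j':=0$ outside the balls. The remainder tends to $0$ in $L^2$ by \eqref{small}. Since $\lambda/\ell\to0$, \eqref{harm} and \eqref{ints} give $\int_{U_{i\alpha}}|\beta_j'|^2=2\pi^2\lambda_{i\alpha}^2(1+o(1))$. By \eqref{scales}, $|\beta_j'|^2$ converges weakly$^*$ to $m$. In particular $(w_j-1)$ is null.

It remains to prove \eqref{orth} for $\beta_j'$. Let $(z_j)$ be null, and put $\tilde z:=h^{-1}z_jh$ on each ball. Since $B_j^h-f_\lambda\sigma$ and $dh$ are bounded,
\[
h^{-1}(\nabla_{B_j}z_j)h=\nabla^\lambda\tilde z+O(|z_j|).
\]
The metric differs from the Euclidean one by $O(\ell^2)$. Hence, up to an error $O(\|z_j\|_2+\ell^2)$, the integral $\int\langle\beta_j',\nabla_{B_j}z_j\rangle$ is the sum over the balls of the Euclidean integrals
\[
\int\langle\chi_\ell\nabla^\lambda w_\lambda,\nabla^\lambda\tilde z\rangle\,dx=-\int\partial_r\chi_\ell\,\partial_rw_\lambda\,\operatorname{Re}\tilde z\,dx .
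\]
Here we have tested the equation in \eqref{harm} with $\chi_\ell\tilde z$, which is allowed because the origin has zero capacity. Since $|\partial_r\chi_\ell\,\partial_rw_\lambda|\le C\lambda^2/\ell^4\le C$, the sum is $O(\|z_j\|_1)$ and tends to $0$. This proves \eqref{orth}, and $(A_j)$ converges to $(A,m)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

\subsection{Compactness and the limit inequality}

\begin{proof}[Proof of Theorem \ref{main}(i)]
We may assume that $A_j\wto A$ in $L^2$. Let $E_*$ be the $\Gamma$-liminf of $\E_{A_j}$ at the constant function $1$. It is finite because $\E_{A_j}(1)=\|A_j\|_2^2$. Along a subsequence there are $w_j\to1$ in $L^2$ with $\E_{A_j}(w_j)\to E_*$. By Lemma \ref{basic}(b) we may assume that $|w_j|\le1$, and then $(w_j-1)$ is null. Let $\beta_j:=\nabla_{A_j}w_j-A$, and extract again so that $|\beta_j|^2$ converges weakly$^*$ to a measure $\mu$.

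If $(z_j)$ is null and $s\in\R$, the definition of $E_*$ gives
\[
E_*\le\liminf_j\E_{A_j}(w_j+sz_j)\le E_*+\liminf_j\,2s\int\langle\nabla_{A_j}w_j,\nabla_{A_j}z_j\rangle+Cs^2 .
\]
Letting $s\to0^\pm$, we see that the last integral tends to $0$. As $\nabla_{A_j}z_j\wto0$, this is \eqref{orth}. By Proposition \ref{corr}, $(A_j)$ converges to $(A,\mu)$. Finally,
\[
\|A\|_2^2+\mu(X)=\E_{A,\mu}(1)\le\liminf_j\|A_j\|_2^2=\|A\|_2^2+\liminf_j\|A_j-A\|_2^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Pass to a subsequence with $w_j$ and $\beta_j$ as in the previous proof. By uniqueness of the limit pair, $|\beta_j|^2$ converges weakly$^*$ to the given $\mu$. For smooth $w$ and any $B\in\A$, the Leibniz rule and $\bar B=-B$ give
\[
d(\bar w\,\nabla_Bw)=\overline{\nabla_Bw}\wedge\nabla_Bw+\bar w\,(dB+B\wedge B)\,w
\]
in distributions. Take self-dual parts with $B=A_j$, and approximate $w_j$ in $H^1$ and a.e.\ by uniformly bounded smooth functions. We obtain
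\[
d^+(\bar w_j\nabla_{A_j}w_j)=\big((-A+\bar\beta_j)\wedge(A+\beta_j)\big)^+ .
\]
Now $\bar w_j\nabla_{A_j}w_j\wto A$ and $\beta_j\wto0$ in $L^2$. Hence
\[
F_A^+=\lim_j(\bar\beta_j\wedge\beta_j)^+\qquad\text{in distributions.}
\]
The forms on the right are bounded in $L^1$, so $F_A^+$ is a finite measure. Let $H_y$ be the support function of $\K_y$. By Lemma \ref{alg}, for every continuous self-dual form $\xi$,
\[
\int\langle\xi,dF_A^+\rangle\le\lim_j\int H_y(\xi(y))\,|\beta_j|^2=\int H_y(\xi(y))\,d\mu .
\]
It follows that $F_A^+=G\mu$ with $G$ bounded. Localising, and letting $\xi$ run through a countable dense family, we get $G(y)\in\K_y$ for $\mu$-a.e.\ $y$.
\end{proof}

\subsection{Attainment of the limit pairs}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Let $(A_n,m_n)$ be given by Lemma \ref{smooth}. For each $n$, Proposition \ref{cloud} gives instantons $A_{n,j}$ converging to $(A_n,m_n)$ as $j\to\infty$. After discarding finitely many terms for each $n$, all these forms lie in one bounded subset of $\A$.

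Add $\|\phi\|_2^2$ to all the energies involved, which does not affect $\Gamma$-convergence. By Lemma \ref{basic}(a) they are then bounded below by a fixed multiple of $(\|\phi\|_4+\|d\phi\|_{4/3})^2$, a coercive and lower semicontinuous functional on $L^2$. They are themselves lower semicontinuous, by Lemma \ref{basic}(c) or as $\Gamma$-limits. On such a class $\Gamma$-convergence is induced by a metric \cite[Chapter 10]{DM}. We can therefore choose $j(n)$ so that $\E_{A_{n,j(n)}}$ $\Gamma$-converges to $\E_{A,\mu}$ and
\[
\|A_{n,j(n)}-A_n\|_1\le\frac1n,\qquad\|A_{n,j(n)}-A_n\|_2^2\le\frac32\int m_n+\frac1n .
\]
Since $A_n\to A$ in $L^2$ and $\int m_n\to\mu(X)$, the instantons $A_{n,j(n)}$ have all the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $A\in\A$ and $F_A^+$ is a finite measure, then $F_A^+$ vanishes on sets of zero capacity, since it belongs to $L^1+H^{-1}$. So $\mu:=\Lambda(F_A^+)$ belongs to $\M$, and Theorem \ref{main}(iii) applies. This proves the sufficiency in (b). It also proves (a), because smooth forms are dense in $L^p$. The necessity in (b) follows from Theorem \ref{main}(i) and (ii).

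For (c), use the Hodge decomposition $A_j-A=d\eta_j+a_j$, with $d^*a_j=0$ and $\eta_j$ of mean zero. Then $\eta_j\wto0$ in $W^{1,p}$ and $a_j\wto0$ in $L^p$. The forms $d^+A_j=-(A_j\wedge A_j)^+$ are bounded in $L^{p/2}$, and hence so are the forms $d^+a_j$. Since $d^*+d^+$ is elliptic and $p/2>1$, the sequence $(a_j)$ is bounded in $W^{1,p/2}$. Thus $a_j\to0$ in $L^1$, and by interpolation in $L^2$.

Let $w_j:=\exp(-\eta_j)$. Then $(w_j-1)$ is null and
\[
|\nabla_{A_j}w_j-A|\le C\min\{1,|\eta_j|\}\,\big(|d\eta_j|+|A|\big)+|a_j| .
\]
The right-hand side tends to $0$ in $L^2$, because $p>2$. Proposition \ref{corr} applies with $\mu=0$, and Theorem \ref{main}(ii) gives $F_A^+=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BPST} A.~A. Belavin, A.~M. Polyakov, A.~S. Schwartz, Yu.~S. Tyupkin. Pseudoparticle solutions of the Yang--Mills equations. \emph{Phys. Lett. B} \textbf{59} (1975), 85--87.

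\bibitem{BGO} L. Boccardo, T. Gallou\"et, L. Orsina. Existence and uniqueness of entropy solutions for nonlinear elliptic equations with measure data. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{13} (1996), 539--551.

\bibitem{B} G.~A. Burnett. The high-frequency limit in general relativity. \emph{J. Math. Phys.} \textbf{30} (1989), 90--96.

\bibitem{CDG} C.~G. Callan, R. Dashen, D.~J. Gross. Toward a theory of the strong interactions. \emph{Phys. Rev. D} \textbf{17} (1978), 2717--2763.

\bibitem{CG} G.-Q.~G. Chen, T.~P. Giron. Weak continuity of curvature for connections in $L^p$. arXiv:2108.13529.

\bibitem{CM} D. Cioranescu, F. Murat. Un terme \'etrange venu d'ailleurs, I and II. In \emph{Nonlinear partial differential equations and their applications, Coll\`ege de France Seminar}, Vols. II and III, Pitman (1982).

\bibitem{DM} G. Dal Maso. \emph{An introduction to $\Gamma$-convergence}. Birkh\"auser (1993).

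\bibitem{DMG} G. Dal Maso, A. Garroni. New results on the asymptotic behaviour of Dirichlet problems in perforated domains. \emph{Math. Models Methods Appl. Sci.} \textbf{4} (1994), 373--407.

\bibitem{D} S.~K. Donaldson. The approximation of instantons. \emph{Geom. Funct. Anal.} \textbf{3} (1993), 179--200.

\bibitem{DK} S.~K. Donaldson, P.~B. Kronheimer. \emph{The geometry of four-manifolds}. Oxford University Press (1990).

\bibitem{FU} D.~S. Freed, K.~K. Uhlenbeck. \emph{Instantons and four-manifolds}. Springer (1984).

\bibitem{HLW} X. Han, J. Li, Y. Wen. Nonclosure of stationary Yang--Mills connections under weak convergence. arXiv:2609.23338.

\bibitem{tH} G. 't Hooft. Computation of the quantum effects due to a four-dimensional pseudoparticle. \emph{Phys. Rev. D} \textbf{14} (1976), 3432--3450.

\bibitem{LU} O.~A. Ladyzhenskaya, N.~N. Ural'tseva. \emph{Linear and quasilinear elliptic equations}. Academic Press (1968).

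\bibitem{MK} V.~A. Marchenko, E.~Ya. Khruslov. \emph{Homogenization of partial differential equations}. Birkh\"auser (2006).

\bibitem{SPW} J. Saunderson, P.~A. Parrilo, A.~S. Willsky. Semidefinite descriptions of the convex hull of rotation matrices. \emph{SIAM J. Optim.} \textbf{25} (2015), 1314--1343.

\bibitem{T82} C.~H. Taubes. Self-dual Yang--Mills connections on non-self-dual 4-manifolds. \emph{J. Differential Geom.} \textbf{17} (1982), 139--170.

\bibitem{T84} C.~H. Taubes. Self-dual connections on 4-manifolds with indefinite intersection matrix. \emph{J. Differential Geom.} \textbf{19} (1984), 517--560.

\bibitem{T92} C.~H. Taubes. The existence of anti-self-dual conformal structures. \emph{J. Differential Geom.} \textbf{36} (1992), 163--253.

\bibitem{U} K.~K. Uhlenbeck. Connections with $L^p$ bounds on curvature. \emph{Comm. Math. Phys.} \textbf{83} (1982), 31--42.

\end{thebibliography}

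\end{document}
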